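\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\DeclareMathOperator{\MIC}{MIC}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{\mathbf{res}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}

\title{Dilatations and Lefschetz theorems for irregular differential equations}
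\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing divisor in a smooth complex projective
variety $X$. Let $R$ be an effective $\Q$-divisor supported on $D$. Let $Y$ be
a smooth divisor transverse to $D$ such that $Y-R$ is ample on $D$. We prove
that a flat bundle on $X\setminus D$ with slopes bounded by $R$ is determined
by its monodromy and its restriction to $Y$. In dimension at least three, every
topologically compatible pair of such data comes from a flat bundle. When $Y$
is ample, this gives the Lefschetz theorems for the differential fundamental
group with modulus $R$ and for De Rham cohomology. The condition on $Y$ is
sharp, does not involve the rank, and allows $Y$ to meet the turning locus.
The proof combines a dilatation with Hartogs-type extension theorems.
\end{abstract}

\maketitle

This paper asks how much of the Stokes phenomenon of a linear system of partial
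differential equations can be read on a hypersurface.

Take an integrable system on $\C^n$
\[
\frac{\partial\Phi}{\partial x_i}=\Omega_i\Phi,\qquad i=1,\dots,n,
\]
where the $\Omega_i$ are square matrices of polynomials. Its solutions are
entire, so it has no monodromy. What distinguishes it from the trivial system
happens at infinity. For $n=1$, this information consists of finitely many
exponential factors, formal exponents and Stokes matrices. For $n\geq2$, the
exponential factors may collide along the \emph{turning locus}. The usual
description by Stokes data then requires blow-ups that depend on the system
\cite{Ked10,Ked11,Moc11}.

For regular singularities, the passage to lower dimension is classical. A
regular system is the same as a local system \cite{Del70}, and the Lefschetz
theorem for the fundamental group reduces local systems to the case of
surfaces. For irregular singularities, no fixed hypersurface can play this
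role. Indeed, the non trivial system satisfied by $e^{f}$ becomes trivial on the
hypersurface $f=0$. One has to bound the irregularity first, and then choose the
hypersurface.

Let $X$ be a smooth connected complex projective variety of dimension
$n\geq 2$. Let $D=\sum D_i$ be a simple normal crossing divisor and put
$U=X\setminus D$. Let $R=\sum r_iD_i$ be an effective $\Q$-divisor. We write
$\MIC(X,R)$ for the category of algebraic flat bundles on $U$, of any rank,
whose highest generic slope along $D_i$ is at most $r_i$ for every $i$. Let $Y$
be a smooth divisor transverse to $D$. Put $Y^\circ=Y\setminus D$ and
$R_Y=R_{|Y}$.

Two simpler objects are attached to $\cM\in\MIC(X,R)$. The first is its local
system of horizontal sections $\cM^\nabla$, which ignores the Stokes phenomenon.
The second is its restriction to $Y^\circ$, which sees the Stokes phenomenon
along $Y\cap D$ only. Let $\cT(X,Y,R)$ be the category of \emph{triples}
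$(\cL,\cN,\alpha)$, where $\cL$ is a local system of finite dimensional complex
vector spaces on $U$, where $\cN\in\MIC(Y,R_Y)$, and where
$\alpha:\cL_{|Y^\circ}\to\cN^\nabla$ is an isomorphism. We get a functor
\[
\res:\MIC(X,R)\longrightarrow\cT(X,Y,R),\qquad
\cM\longmapsto(\cM^\nabla,\cM_{|Y^\circ},\mathrm{id}).
\]
Our main result is the following

\begin{theorem}\label{main}
Suppose that $Y-R$ is ample on every component of $D$.
\begin{enumerate}
\item The functor $\res$ is fully faithful. Every subobject of $\res\cM$ comes
from a flat subbundle of $\cM$.
\item If $n\geq3$, the functor $\res$ is an equivalence of categories.
\end{enumerate}
\end{theorem}

In other words, \textbf{from dimension three on, a Stokes structure along $D$ is
the same as a Stokes structure along a sufficiently positive hyperplane section
of $D$}. Neither the rank nor the formal type is fixed, and $Y$ need not be
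generic. Ampleness cannot be weakened to nefness, and (2) fails for $n=2$. See
\ref{sharp} for both examples. For surfaces we do not describe the essential
image of $\res$.

Several results in this direction are known. Cotti, Dubrovin and Guzzetti
\cite{CDG19}, and then Teyssier \cite[Th.~4]{Tey18} in general, proved that a
germ of connection is determined by its restriction to a curve, \emph{once its
formal completion along $D$ is given}. Hu and Teyssier \cite{HT24} proved that
flat bundles of bounded rank and irregularity are distinguished by a finite
number of generic hyperplane sections, a number which depends on the rank. They
also obtained a Lefschetz theorem for differential Galois groups over
uncountable fields. Mochizuki \cite{Moc26} proved that these flat bundles form a
bounded family, which answered a question of Esnault and Langer. We know of no
earlier theorem extending irregular flat bundles of arbitrary rank from a
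hypersurface to the ambient variety.

Let us sketch the proof of Theorem~\ref{main}. Suppose that locally
$D=\{x=0\}$, $Y=\{y=0\}$ and $R=rD$ with $r$ a positive integer. In a suitable
lattice, $\nabla_{\partial_y}$ has a pole of order at most $r$. So the
connection has no pole in the direction of the variable $u=y/x^r$. Cauchy's
theorem then propagates a meromorphic structure given on $u=0$ to all values of
$u$. The charts $(x,u)$ glue with $U$ into a manifold $X_R$, the
\emph{dilatation}, and a triple gives a coherent analytic sheaf on $X_R$. The
positivity of $Y-R$ implies that \textbf{$X_R$ is a compact complex space with
finitely many points removed}. Meromorphic functions extend across these points
if $n\geq2$, which yields (1). Reflexive sheaves extend across them if
$n\geq3$, which produces an algebraic flat bundle on $U$. A maximum principle
finally shows that its slopes along $D$ are bounded by $R$.

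We turn to applications. The category $\MIC(X,R)$ is Tannakian. Let $\pi(X,R)$
be its group at a base point chosen in $Y^\circ$. This is the \emph{differential
fundamental group with modulus $R$}. For $R=0$, it is the pro-algebraic
completion of $\pi_1(U)$.

\begin{theorem}\label{lefschetz}
Suppose that $Y$ is ample, and that $Y-R$ is ample on every component of $D$.
Then the morphism
\[
\pi(Y,R_Y)\longrightarrow\pi(X,R)
\]
is faithfully flat. It is an isomorphism if $n\geq3$.
\end{theorem}

Thus the classification of flat bundles with slopes bounded by $R$ reduces, in
all ranks at once, to one surface. All their differential Galois groups are
computed on one explicit curve (corollary~\ref{curve}). Theorem~\ref{lefschetz}
is a non abelian De Rham counterpart of the Lefschetz theorem of Kerz and Saito
\cite{KS14} for the abelian fundamental group with modulus. For the
corresponding questions on \'etale coverings in positive characteristic, which
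go back to Deligne, we refer to \cite{EK16,HT25}.

The same geometry applies to cohomology. The next statement is standard for a
hypersurface which is non characteristic for $\cM$. The point is that no such
assumption is made.

\begin{theorem}\label{cohomology}
Under the assumptions of Theorem~\ref{lefschetz}, for every $\cM\in\MIC(X,R)$,
the restriction map
\[
H^k_{\dR}(U,\cM)\longrightarrow H^k_{\dR}(Y^\circ,\cM_{|Y^\circ})
\]
is bijective for $k<n-1$ and injective for $k=n-1$.
\end{theorem}

The paper is organized as follows. Section~1 collects what we need on slopes and
lattices. In section~2, we study the dilatation and attach a coherent sheaf to
each triple. Section~3 contains the maximum principle. Theorem~\ref{main} is
proved in section~4. The last section gives the proofs of
Theorems~\ref{lefschetz} and~\ref{cohomology}.

\section{Flat bundles with bounded irregularity}

\subsection{Why dilatations?}
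For a meromorphic function $a$, let $\cE^a$ be the rank one connection $d+da$.
The characteristic variety of $\cE^{y/x}$ contains the whole cotangent space at
the origin. Such points move with the connection, so in general no hypersurface
is non characteristic for all objects of $\MIC(X,R)$. After the substitution
$y=xu$, however, $\cE^{y/x}$ becomes $\cE^{u}$, which has no singularity. The
dilatation performs this simplification along $Y$ for all of $\MIC(X,R)$
simultaneously.

Using dilatations to handle bounded ramification is an idea from the theory of
Abbes and Saito in positive characteristic, see \cite{AS11}. The extension
theorem for coherent sheaves in codimension three was applied to meromorphic
connections by Malgrange \cite{Mal04}. The general pattern, with full
faithfulness in dimension two and effectivity in dimension three, is that of
Grothendieck's Lefschetz theory \cite{SGA2}.

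\subsection{Relation with \cite{Tey18}}
The connections compared in \cite[Th.~3 and~4]{Tey18} are marked, that is,
formally identified along $D$ with a fixed connection. Here there is no marking,
and the exponential factors themselves have to be recovered from $Y$. This is
impossible locally, since $\cE^{y/x}$ has trivial monodromy and trivial
restriction to $y=0$. The compactness of $D$ and the positivity of $Y-R$ replace
the marking. We use neither Stokes torsors nor resolution of turning points.

\subsection{Geometric setup}
We keep the notations of the introduction. Transversality means that $Y+D$ is a
simple normal crossing divisor. We do not assume that $Y$ is connected. Put
$K=\C(X)$, and write $\cM_K$ for the generic fibre of a flat bundle $\cM$. Let
$\Theta=T_X(-\log D)$, and let $\Theta_Y$ be the analogous sheaf for
$(Y,Y\cap D)$. Both inclusions $U\to X$ and $Y^\circ\to Y$ are denoted by $j$.

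From now on, $Y-R$ is assumed to be ample on every $D_i$.

\subsection{Lattices}\label{lattices}
Let $(x,t_2,\dots,t_n)$ be \'etale coordinates at the generic point of $D_i$,
with $D_i=\{x=0\}$. Put $k=\C(D_i)$. We recall the Levelt--Turrittin theorem for
integrable connections, see \cite{And07,Ked10}. There exist a finite extension
$k'/k$, a root $\varpi=x^{1/e}$ and a decomposition
\begin{equation}\label{LT}
\cM_K\otimes_K k'((\varpi))=\bigoplus_a\cE^a\otimes\mathcal{R}_a,
\qquad a\in\varpi^{-1}k'[\varpi^{-1}],
\end{equation}
where each $\mathcal{R}_a\neq0$ has a $k'[[\varpi]]$-lattice stable under
$x\partial_x$ and the $\partial_{t_l}$. The highest generic slope of $\cM$ along
$D_i$ is the largest pole order in $x$ of the $a$. We denote it by $s_i(\cM)$.

\begin{lemma}\label{eigen}
Let $s\geq0$ be an integer.
\begin{enumerate}
\item We have $s_i(\cM)\leq s$ if and only if $\cM_K$ has an
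$\cO_{X,D_i}$-lattice $\Lambda$ stable under $x^s\Theta$.
\item Suppose that $s\geq1$ and let $\Lambda$ be such a lattice. Let $\xi$ be
$x\partial_x$ or one of the $\partial_{t_l}$. Then the eigenvalues of
$x^s\nabla_\xi$ on $\Lambda/x\Lambda$ are the values at $x=0$ of the
$x^s\xi(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the sum of the lattices of the $\mathcal{R}_a$. If
$s_i(\cM)\leq s$, then $\Lambda'$ is stable under $x^s\Theta$, and so is the
lattice $\Lambda'\cap\cM_K$. If some $a$ has a pole of order greater than $s$,
the iterates of $x^s\nabla_{x\partial_x}$ are unbounded on
$\cE^a\otimes\mathcal{R}_a$, so that no lattice is stable. This proves (1).

Put $T=x^s\nabla_\xi$. Assertion (2) is clear on $\Lambda'/\varpi\Lambda'$. It
remains to see that the characteristic polynomial of $T$ on
$\Lambda_1/\varpi\Lambda_1$ is the same for all $T$-stable
$k'[[\varpi]]$-lattices $\Lambda_1$. Since $s\geq1$, multiplication by $\varpi$
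identifies $\Lambda_1/\varpi\Lambda_1$ with $\varpi\Lambda_1/\varpi^2\Lambda_1$
compatibly with $T$. If $\varpi\Lambda_1\subset\Lambda_2\subset\Lambda_1$, both
reductions are thus extensions of $\Lambda_1/\Lambda_2$ and
$\Lambda_2/\varpi\Lambda_1$ in some order. The general case follows by using the
chain $\Lambda_2+\varpi^m\Lambda_1$, $m\in\mathbb{Z}$.
\end{proof}

Suppose that $R$ is integral, and put $\fg=\Theta(-R)$. An \emph{$R$-lattice} of
$\cM$ is a coherent $\cO_X$-submodule of $j_*\cM$ which equals $\cM$ on $U$ and
is stable under $\fg$. By lemma~\ref{eigen}, $\cM$ lies in $\MIC(X,R)$ if and
only if it has an $R$-lattice. It then has a reflexive one, formed by the
sections of $j_*\cM$ lying in a chosen stable lattice at the generic point of
each $D_i$.

The sheaf $\Theta_Y$ is generated by the restrictions of the sections of
$\Theta$ tangent to $Y$. Hence the image of an $R$-lattice in
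$j_*(\cM_{|Y^\circ})$ is an $R_Y$-lattice. In particular
$\cM_{|Y^\circ}\in\MIC(Y,R_Y)$.

\subsection{Ramified covers}\label{kawamata}
We use Kawamata's covering construction \cite[Th.~1-1-1]{KMM87}, with auxiliary
divisors chosen transverse to $Y$. For every $m\geq1$, it provides a divisor $B$
such that $Y+D+B$ has simple normal crossings, and a finite Galois cover
$\nu:X'\to X$ with $X'$ smooth and projective. \'Etale locally, $\nu$ extracts
$m$-th roots of equations of the components of $D+B$. We call $\nu$ a
\emph{Kawamata cover}.

The divisor $Y'=\nu^*Y$ is smooth and transverse to the simple normal crossing
divisor $D'=\nu^{-1}(D)_{\mathrm{red}}$. The divisor $Y'-\nu^*R$ is ample on the
components of $D'$. Slopes are multiplied by $m$, so that $\cM\in\MIC(X,R)$ if
and only if $\nu^*\cM\in\MIC(X',\nu^*R)$. The same holds on $Y$. Choosing $m$
such that $\nu^*R$ is integral, we see that $\res$ is well defined for every
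$\Q$-divisor $R$.

\section{The dilatation}\label{secdil}

In sections~\ref{secdil} and~\ref{secmax}, all the $r_i$ are \emph{positive
integers}.

\subsection{Definition}\label{defdil}
Let $p:\widetilde X\to X$ be the blow-up of the ideal $\cO(-Y)+\cO(-R)$. Near a
point of $Y\cap D$, choose coordinates $(x_1,\dots,x_l,y,z)$, where $z$ stands
for the remaining variables, such that
\[
Y=\{y=0\},\qquad R=\{g=0\},\qquad g=x_1^{r_1}\cdots x_l^{r_l}.
\]
Then $\widetilde X$ is covered by the two charts $\{y=gu\}$ and $\{g=yw\}$. The
first is smooth, with coordinates $(x,u,z)$. The second is a hypersurface which
is regular in codimension one. So $\widetilde X$ is normal.

The strict transforms $\widetilde Y=\{u=0\}$ and $\widetilde R=\{w=0\}$ are
disjoint Cartier divisors. They map isomorphically to $Y$ and to the scheme $R$.
Since $\widetilde R-\widetilde Y=p^*(R-Y)$, we have
\begin{equation}\label{normal}
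\cO(\widetilde R)_{|\widetilde R}\simeq\cO(R-Y)_{|R}.
\end{equation}
The \emph{dilatation} is the smooth variety
$X_R=\widetilde X\setminus\widetilde R$. It is the disjoint union of $U$ and of
the divisor $\Delta=\{g=0\}$. The projection $\Delta\to Y\cap D$ is a line
bundle, with fibre coordinate $u$ and zero section $\Delta\cap\widetilde Y$. Let
$\kappa:U\to X_R$ be the inclusion. We identify $\widetilde Y$ with $Y$.

In the coordinates $(x,u,z)$, the generators $g\partial_y$,
$gx_i\partial_{x_i}$ and $g\partial_z$ of $\fg$ read
\begin{equation}\label{fields}
\partial_u,\qquad g\,(x_i\partial_{x_i}-r_iu\partial_u),\qquad g\,\partial_z.
\end{equation}
In particular, $\fg$ acts on $\cO_{X_R}$. In the rest of this section, all
spaces and sheaves are analytic.

\subsection{The Hartogs property}\label{contraction}
By \eqref{normal}, the normal bundle of $\widetilde R$ is negative. Grauert's
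criterion \cite[\S3, Satz~8]{Gra62} states that a compact Cartier divisor with
negative normal bundle is exceptional. Hence there are a normal compact complex
space $\overline X$, a finite subset $P\subset\overline X$ and a proper map
\[
q:\widetilde X\longrightarrow\overline X
\]
such that $q^{-1}(P)=\widetilde R$ as a set, and such that $q$ identifies $X_R$
with $\overline X\setminus P$.

\begin{lemma}\label{hartogs}
\begin{enumerate}
\item Every meromorphic function on $X_R$ belongs to $K$.
\item If $n\geq3$, every reflexive coherent sheaf on $X_R$ extends to a coherent
sheaf on $\widetilde X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Levi's theorem \cite[Ch.~9]{GR84}, meromorphic functions on a normal space
extend across analytic subsets of codimension at least two. So a meromorphic
function on $X_R$ is meromorphic on $\overline X$, hence on $X$, hence rational.

For (2), we use the theorem of Trautmann, Frisch--Guenot and Siu
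\cite{Tra67,FG69,Siu69}: a reflexive coherent sheaf on a punctured ball of
dimension at least three has a coherent direct image on the ball. Let $F$ be
reflexive on $X_R$. Near a point of $P$, choose a finite map from $\overline X$
onto a ball in $\C^n$, for which this point is the only preimage of the centre.
The push-forward of $F$ to the punctured ball is torsion free, and its sections
extend across subsets of codimension two. So it is reflexive, and its direct
image on the ball is coherent. Hence the direct image of $F$ on $\overline X$ is
coherent. Its pull-back by $q$ extends $F$.
\end{proof}

\subsection{Parallel transport}\label{transportsec}
Let $\cL$ be a local system on $U$. Put $\cV=\cL\otimes\cO_U$, with its natural
connection. A \emph{$\fg$-extension} of $\cV$ over an open subset of $X_R$ is a
coherent subsheaf of $\kappa_*\cV$ which equals $\cV$ on $U$ and is stable under
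$\fg$. It is automatically torsion free.

Let $\Omega$ be a unit polydisc centred at a point of $Y\cap D$, with
coordinates as in \ref{defdil}. Its preimage in $X_R$ is
\[
W=\{(x,u,z)\ ;\ (x,z)\in Y\cap\Omega,\ |g(x)u|<1\}.
\]
Let $\rho:W\to Y\cap\Omega$ be the projection $(x,u,z)\mapsto(x,z)$. Its fibres
are discs over $Y^\circ$, and whole complex lines over $Y\cap D$. Parallel
transport along the discs identifies $\cV_{|W\cap U}$ with
$\rho^*(\cV_{|Y^\circ\cap\Omega})$ as flat bundles. By an \emph{analytic
$R_Y$-lattice}, we mean a coherent subsheaf of $j_*(\cV_{|Y^\circ})$ which
equals $\cV_{|Y^\circ}$ on $Y^\circ$ and is stable under $\Theta_Y(-R_Y)$.

\begin{lemma}\label{transport}
The assignments $F\mapsto F_{|\widetilde Y}$ and $E\mapsto\rho^*E$ are inverse
bijections between $\fg$-extensions of $\cV$ over $W$ and analytic
$R_Y$-lattices over $Y\cap\Omega$.
\end{lemma}

\begin{proof}
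Let $E$ be an analytic $R_Y$-lattice. Since $\rho$ is smooth, $\rho^*E$ is
torsion free. So it embeds in $\kappa_*\cV$. It is stable under $\fg$ by
\eqref{fields}.

Conversely, let $F$ be a $\fg$-extension. By \eqref{fields}, $F$ is stable under
$\nabla_{\partial_u}$, which is a connection on $F$ relative to $\rho$. The
relative Cauchy theorem \cite[I~2.23]{Del70} states that the kernel $F^0$ of
such a connection is locally the sheaf theoretic inverse image of a coherent
sheaf on the base, and that $F=\cO_W\otimes_{\rho^{-1}\cO}F^0$. As $W$ is stable
under $u\mapsto tu$ for $t\in[0,1]$, we get $F^0=\rho^{-1}E$ with
$E=F_{|\widetilde Y}$. Thus $F=\rho^*E$, and over $U$ this identification is
parallel transport. The sheaf $E$ is torsion free because $F$ is, so it embeds
in $j_*(\cV_{|Y^\circ})$. The last two kinds of vector fields in \eqref{fields}
are tangent to $\widetilde Y$, and their restrictions generate
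$\Theta_Y(-R_Y)$. Hence $E$ is an analytic $R_Y$-lattice.
\end{proof}

\subsection{The sheaf attached to a triple}

\begin{proposition}\label{sheaf}
Let $(\cL,\cN,\alpha)\in\cT(X,Y,R)$. Let $E$ be an $R_Y$-lattice of $\cN$.
\begin{enumerate}
\item There is a unique $\fg$-extension $F$ of $\cV=\cL\otimes\cO_U$ over $X_R$
such that $\alpha$ identifies $F_{|\widetilde Y}$ with $E^{\an}$. If $E$ is
reflexive, so is $F$.
\item Suppose that the triple is $\res\cM$, and that $E$ is the image of an
$R$-lattice $G$ of $\cM$. Then $F$ is the $\cO_{X_R}$-submodule of $\kappa_*\cV$
generated by $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
The open sets $W$ from \ref{transportsec} cover $\Delta$. On each of them,
lemma~\ref{transport} forces $F=\rho^*E^{\an}$. This gives uniqueness, and
reflexivity since $\rho$ is flat.

We have to check that the subsheaves of $\kappa_*\cV$ defined by two polydiscs
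$\Omega_1$ and $\Omega_2$ agree where both are defined. This is clear on $U$.
Around a point of $Y\cap D\cap\Omega_1\cap\Omega_2$, choose a third polydisc
$\Omega\subset\Omega_1\cap\Omega_2$. Over the preimage of $\Omega$, both
subsheaves are $\fg$-extensions restricting to $E^{\an}$. They are equal by
lemma~\ref{transport}. This proves (1).

The module generated by $G$ is the analytification of $p^*G$ modulo torsion. It
is stable under $\fg$, because $\fg$ preserves $G$ and $\cO_{X_R}$. So it is a
$\fg$-extension. By lemma~\ref{transport}, its restriction to $\widetilde Y$ is
a subsheaf of $j_*(\cV_{|Y^\circ})$, and this subsheaf is generated by the image
of $G$. Hence (2) follows from uniqueness.
\end{proof}

\section{A maximum principle for slopes}\label{secmax}

\subsection{Statement}
The divisor $D$ does not appear on $X_R$. We show here that the slopes along $D$
are nevertheless controlled on $X_R$.

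Let $Z$ be a component of $Y\cap D_i$, with generic point $\zeta$. Its preimage
$\Delta_Z$ in $X_R$ is a prime divisor. Let $A_Z\subset K$ be the local ring of
$X_R$ along $\Delta_Z$, and let $v_Z$ be its valuation. If $x$ and $y$ are
equations of $D_i$ and $Y$ at $\zeta$, then $v_Z$ is the monomial valuation with
$v_Z(x)=1$ and $v_Z(y)=r_i$. In particular,
\begin{equation}\label{monomial}
v_Z(h)\leq r_i\ord_Z(h_{|D_i})\qquad\text{for every }h\in\cO_{X,\zeta}.
\end{equation}

\begin{proposition}\label{maximum}
Let $\cM$ be a flat bundle on $U$. Suppose that for every $i$ and every
component $Z$ of $Y\cap D_i$, the space $\cM_K$ has an $A_Z$-lattice stable
under $\fg_\zeta$. Then $\cM\in\MIC(X,R)$.
\end{proposition}

\subsection{Proof of proposition~\ref{maximum}}
Put $\lambda=\max_i s_i(\cM)/r_i$, and suppose for a contradiction that
$\lambda>1$. Near the points $\zeta$, a Kawamata cover only ramifies along $D$.
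So it preserves $\lambda$, and it preserves the hypothesis by extension of
scalars. We can therefore assume that $\lambda R$ is integral. Fix $i$ with
$s_i(\cM)=\lambda r_i$, and put $r=r_i$ and $s=\lambda r$. Let $G$ be a
reflexive $\lambda R$-lattice of $\cM$.

\smallskip\noindent\emph{Step 1: a non zero section on $D_i$.}
Let $x$ be a local equation of $D_i$. The class of $x\partial_x$ in
$\Theta_{|D_i}$ does not depend on the coordinates. Hence
$\nabla_{x\partial_x}$ induces a globally defined $\cO_{D_i}$-linear map
\[
\varphi:G_{|D_i}\longrightarrow G_{|D_i}\otimes\cO(\lambda R).
\]
Since $G$ is reflexive, it is locally free outside a subset of codimension three
in $X$. So the coefficients of the characteristic polynomial of $\varphi$ are
sections
\[
c_m\in H^0(D_i,\cO(m\lambda R)_{|D_i}),\qquad 1\leq m\leq\operatorname{rank}\cM.
\]
For $a$ as in \eqref{LT}, let $f_a\in k'$ be the coefficient of $x^{-s}$ in $a$.
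By lemma~\ref{eigen}, the eigenvalues of $\varphi$ in the frame $x^{-s}$ are the
$-sf_a$. As $s=s_i(\cM)$, some $f_a$ is non zero. Thus some $c_m$ is non zero.

\smallskip\noindent\emph{Step 2: an estimate along $Y\cap D_i$.}
Let $Z$ be a component of $Y\cap D_i$. Choose \'etale coordinates $(x,y,z)$ at
$\zeta$, and use them in \eqref{LT}. Let $\xi$ be $x\partial_x$ or $\partial_y$,
and put $T=x^s\nabla_\xi$. The module $G_\zeta$ is free. Choose a basis
$\mathbf e$ and write $T^m\mathbf e=M_m\mathbf e$, where $M_m$ is a matrix over
$\cO_{X,\zeta}$. From $M_{m+1}=x^s\xi(M_m)+M_mM_1$, we get
\[
M_m\equiv M_1^m \pmod x.
\]
Let $\Lambda$ be the $A_Z$-lattice given by the hypothesis. It is stable under
$x^r\nabla_\xi$, and so is $x^b\Lambda$ for every integer $b$. Therefore
$T(x^b\Lambda)\subset x^{b+s-r}\Lambda$. Since $x$ is a uniformizer of $A_Z$,
and since $\Lambda$ is commensurable with the lattice spanned by $\mathbf e$,
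there is a constant $C$ such that
\[
v_Z(M_m)\geq m(s-r)-C\qquad\text{for every }m.
\]
By \eqref{monomial}, the entries of $(M_1)_{|D_i}^m$ vanish along $Z$ to order
at least $m(\lambda-1)-C/r$. Let $\omega$ be any extension of $\ord_Z$ to $k'$.
Letting $m$ tend to infinity, we see that the eigenvalues of $(M_1)_{|D_i}$ have
valuation at least $\lambda-1$. By lemma~\ref{eigen}, applied to both choices of
$\xi$, this means that
\[
\omega(f_a)\geq\lambda-1>0\qquad\text{and}\qquad
\omega(\partial_yf_a)\geq\lambda-1 .
\]
If $f_a\neq0$, its Puiseux expansion in $y$ starts with a positive exponent.
Since the characteristic is zero, $\omega(\partial_yf_a)=\omega(f_a)-1$. Hence
$\omega(f_a)\geq\lambda$ for every $a$. It follows that
$\ord_Zc_m\geq m\lambda$ for every $m$.

\smallskip\noindent\emph{Step 3: conclusion.}
Take $m$ such that $c_m\neq0$. By step 2, the divisor of $c_m$ is at least
$m\lambda\,Y_{|D_i}$. So $(R-Y)_{|D_i}$ is $\Q$-linearly equivalent to an
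effective $\Q$-divisor. This is impossible, because $(Y-R)_{|D_i}$ is ample and
$D_i$ is projective of positive dimension. Proposition~\ref{maximum} is proved.
\qed

\section{Extension of triples}

\subsection{Extending subobjects}

\begin{proposition}\label{sub}
Suppose that all the $r_i$ are positive integers. Let $\cM\in\MIC(X,R)$, and let
$(\cL',\cN')$ be a subobject of $\res\cM$. Then there is a flat subbundle
$\cM'\subset\cM$ such that $\res\cM'=(\cL',\cN')$.
\end{proposition}

\begin{proof}
Let $G$ be an $R$-lattice of $\cM$, and let $E$ be its image in
$j_*(\cM_{|Y^\circ})$. Then $E'=E\cap j_*\cN'$ is an $R_Y$-lattice of $\cN'$.
Let $F$ and $F'$ be the sheaves on $X_R$ attached by proposition~\ref{sheaf} to
$E$ and $E'$. The local formulas $F=\rho^*E^{\an}$ and $F'=\rho^*E'^{\,\an}$
show that $F'$ is a coherent subsheaf of $F$.

Fix a basis of $\cM_K$. By proposition~\ref{sheaf}~(2), it is a meromorphic
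frame of $F$ on $X_R$. In this frame, the ratios of the Pl\"ucker coordinates of
$F'$ are meromorphic functions on $X_R$. By lemma~\ref{hartogs}~(1), they are
rational.

Consequently, there is a subspace $\cM'_K\subset\cM_K$ which spans
$\cL'\otimes\cO$ over a dense Zariski open subset of $U$. This subspace is
stable under $\nabla$. So $\cM'=\cM\cap\cM'_K$ is a coherent subsheaf stable
under $\nabla$, that is, a flat subbundle. Its local system is $\cL'$. The
subbundles $\cM'_{|Y^\circ}$ and $\cN'$ of $\cM_{|Y^\circ}$ have the same
horizontal sections, hence they are equal.
\end{proof}

\subsection{Extending objects}

\begin{proposition}\label{ext}
Suppose that $n\geq3$ and that all the $r_i$ are positive integers. Then every
triple $(\cL,\cN,\alpha)$ is isomorphic to $\res\cM$ for some $\cM\in\MIC(X,R)$.
\end{proposition}

\begin{proof}
Choose a reflexive $R_Y$-lattice $E$ of $\cN$. Let $F$ be the reflexive sheaf on
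$X_R$ given by proposition~\ref{sheaf}. By lemma~\ref{hartogs}~(2), it extends
to a coherent analytic sheaf $\widetilde F$ on $\widetilde X$. The coherent
sheaf $p_*\widetilde F$ is algebraic by GAGA. Let $\cM$ be its restriction to
$U$. This is an algebraic vector bundle with $\cM^{\an}=\cL\otimes\cO_U$. By
construction, every element of $\cM_K$ is a meromorphic section of $F$ on $X_R$.
A basis of $\cM_K$ is thus a meromorphic frame of $F$.

Since $F$ is stable under $\fg$, the matrix of $\nabla_\xi$ in such a basis is
meromorphic on $X_R$ for every rational vector field $\xi$. By
lemma~\ref{hartogs}~(1), it is rational. So the connection on $\cM^{\an}$ is
algebraic, and $\cM$ is a flat bundle with $\cM^\nabla=\cL$.

Let $\sigma\in\cM_K$ be regular at the generic point of a component of $Y$. Its
restriction to that component is a meromorphic section of
$F_{|\widetilde Y}=E^{\an}$. By GAGA, it is a rational section of $\cN$. Hence
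the isomorphism $\cM_{|Y^\circ}^{\an}\to\cN^{\an}$ defined by $\alpha$ is
algebraic.

It remains to bound the slopes. Let $Z$ be a component of some $Y\cap D_i$. The
sheaf $F$ is locally free at a general point of $\Delta_Z$. The matrix comparing
a local frame of $F$ with a basis of $\cM_K$ is meromorphic there, and so is its
inverse. Therefore the elements of $\cM_K$ which are holomorphic sections of $F$
at a general point of $\Delta_Z$ form an $A_Z$-lattice. This lattice is stable
under $\fg_\zeta$. Proposition~\ref{maximum} now gives $\cM\in\MIC(X,R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{proofmain}
Let $R$ be an arbitrary effective $\Q$-divisor as in the theorem. For every
small enough rational $\epsilon>0$, the divisor $R_\epsilon=R+\epsilon D$ still
satisfies the ampleness assumption. Choose a Kawamata cover $\nu:X'\to X$, with
group $\Gamma$, such that $R'=\nu^*R_\epsilon$ is integral.
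Propositions~\ref{sub} and~\ref{ext} apply to $(X',Y',R')$.

We first prove (1). Let $(\cL',\cN')$ be a subobject of $\res\cM$. By
proposition~\ref{sub}, $\nu^*\cL'\otimes\cO$ is an algebraic subbundle of
$\nu^*\cM$. So the ratios of the Pl\"ucker coordinates of $\cL'\otimes\cO$ in a
basis of $\cM_K$ become rational on $X'$. Being $\Gamma$-invariant, they are
rational on $X$. The last paragraph of the proof of proposition~\ref{sub} then
produces the required subbundle of $\cM$.

The functor $\res$ is clearly faithful. Let $\phi:\res\cM_1\to\res\cM_2$ be a
morphism. Its graph is a subobject of $\res(\cM_1\oplus\cM_2)$, so it comes from
a flat subbundle of $\cM_1\oplus\cM_2$. This subbundle projects isomorphically
to $\cM_1$, as one checks on local systems. It is thus the graph of a morphism
inducing $\phi$. This proves (1).

We now prove (2). Let $\tau=(\cL,\cN,\alpha)$ be a triple. By
proposition~\ref{ext}, we have $\nu^*\tau\simeq\res\cM'$ with
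$\cM'\in\MIC(X',R')$. By (1), the $\Gamma$-equivariant structure of $\nu^*\tau$
comes from an algebraic one on $\cM'$. Put
$\cM_\epsilon=(\nu_*\cM')^\Gamma$. This is an algebraic coherent sheaf on $U$
whose analytification is $\cL\otimes\cO_U$. Hence it is a vector bundle, and
$\nu^*\cM_\epsilon=\cM'$. The connection on $\cL\otimes\cO_U$ and the
isomorphism defined by $\alpha$ are algebraic after pull-back by $\nu$, so they
are algebraic. By \ref{kawamata}, we obtain $\cM_\epsilon\in\MIC(X,R_\epsilon)$
with $\res\cM_\epsilon\simeq\tau$.

For $\epsilon'<\epsilon$, assertion (1) for $R_\epsilon$ gives
$\cM_{\epsilon'}\simeq\cM_\epsilon$. So $s_i(\cM_\epsilon)\leq r_i+\epsilon'$
for all small $\epsilon'>0$. Therefore $\cM_\epsilon\in\MIC(X,R)$, and
Theorem~\ref{main} is proved. \qed

\subsection{Sharpness}\label{sharp}
Let $X=\PP^n$ and let $D$ be the hyperplane at infinity. Let $Y$ be the closure
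of $\{f=0\}$, where $f$ is a general polynomial of degree $d\geq1$. For $R=dD$,
the restriction of $Y-R$ to $D$ is trivial, hence nef. The flat bundle $\cE^f$
lies in $\MIC(X,R)$ and is non trivial, but $\res\cE^f$ is trivial. So (1) fails
for $R=dD$, while it holds for $R=rD$ with any $r<d$.

Let now $X=\PP^1\times\PP^1$, let $R=D=\{\infty\}\times\PP^1$ and let
$Y=\PP^1\times\{0,1\}$. Then $Y-R$ has degree two on $D$. Let $t$ be the
coordinate on the first factor. Take $\cL$ trivial, and take $\cN$ equal to
$\cE^t$ on one component of $Y^\circ$ and trivial on the other. A rank one flat
bundle on $\mathbb{A}^1\times\PP^1$ is pulled back from $\mathbb{A}^1$, so it
cannot restrict to $\cN$. Thus (2) fails for $n=2$.

\section{Lefschetz theorems}

In this section, $Y$ is ample. The Lefschetz theorem for quasi-projective
varieties \cite[II~1.2]{GM88} states that $U$ is $(n-1)$-connected relative to
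its intersection with a small neighbourhood of $Y$. By transversality, this
intersection retracts on $Y^\circ$. Hence
\begin{equation}\label{top}
\text{the pair $(U,Y^\circ)$ is $(n-1)$-connected.}
\end{equation}

\subsection{Proof of Theorem~\ref{lefschetz}}
By \eqref{top}, $Y^\circ$ is connected and $\pi_1(Y^\circ)\to\pi_1(U)$ is
surjective. Let $\cM\in\MIC(X,R)$, and let $\cN'$ be a flat subbundle of
$\cM_{|Y^\circ}$. Then $\cN'^{\,\nabla}$ extends to a local subsystem of
$\cM^\nabla$. By Theorem~\ref{main}~(1), $\cN'$ is the restriction of a flat
subbundle of $\cM$. Applied to graphs as in \ref{proofmain}, this shows that the
restriction functor
\[
\MIC(X,R)\longrightarrow\MIC(Y,R_Y)
\]
is fully faithful. A tensor functor which is fully faithful, and whose image is
stable under subobjects, induces a faithfully flat morphism of Tannakian groups
\cite[2.21]{DM82}. This gives the first assertion.

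If $n\geq3$, the map $\pi_1(Y^\circ)\to\pi_1(U)$ is bijective by \eqref{top}. So
the forgetful functor $\cT(X,Y,R)\to\MIC(Y,R_Y)$ is an equivalence. We conclude
with Theorem~\ref{main}~(2). \qed

\subsection{Restriction to a curve}
Iterating Theorem~\ref{lefschetz} gives the following

\begin{corollary}\label{curve}
Let $Y_1,\dots,Y_{n-1}$ be smooth ample divisors such that $D+\sum Y_l$ has
simple normal crossings. Suppose that each $Y_l-R$ is ample on every component
of $D$. Put $C=Y_1\cap\dots\cap Y_{n-1}$.
\begin{enumerate}
\item Every $\cM\in\MIC(X,R)$ has the same differential Galois group as its
restriction to $C\setminus D$.
\item Two objects of $\MIC(X,R)$ are isomorphic if and only if their
restrictions to $C\setminus D$ are.
\item If $n\geq3$, the category $\MIC(X,R)$ is equivalent to $\MIC(S,R_{|S})$,
where $S$ is the surface $Y_1\cap\dots\cap Y_{n-2}$.
\end{enumerate}
\end{corollary}

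Let us return to the polynomial system of the introduction. If the entries of
the $\Omega_i$ have degree at most $e$, its slopes at infinity are at most
$e+1$. So its differential Galois group can be computed on any curve cut out by
hypersurfaces of degree at least $e+2$ that form, with the hyperplane at
infinity, a simple normal crossing divisor. By \ref{sharp}, the bound $e+2$ is
optimal. Conversely, let $Y\subset\PP^n$, $n\geq3$, be a smooth hypersurface of
degree $d$ transverse to the hyperplane at infinity. Then every flat bundle on
$Y\cap\C^n$ with slopes less than $d$ extends uniquely to a flat bundle on
$\C^n$ with slopes less than $d$.

\subsection{Proof of Theorem~\ref{cohomology}}
For a Kawamata cover with group $\Gamma$, the De Rham cohomology groups of $\cM$
and $\cM_{|Y^\circ}$ are the $\Gamma$-invariants of those of their pull-backs.
After replacing $R$ by $R_\epsilon$ and passing to such a cover, we can assume
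that all the $r_i$ are positive integers.

Let $X^\sharp\to\widetilde X$ be a resolution of singularities which is an
isomorphism over $X_R$. The complement of $U$ in $X^\sharp$ is a divisor. Let
$\cM^\sharp$ and $\cM_Y$ be the analytifications of the direct images of $\cM$
on $X^\sharp$ and of $\cM_{|Y^\circ}$ on $Y$. They are holonomic
$\mathcal{D}$-modules. We place De Rham complexes in non negative degrees. By
GAGA, the map to be studied is the composite
\[
R\Gamma(X^\sharp,\DR\cM^\sharp)\xrightarrow{\ a\ }
R\Gamma(X_R,\DR\cM^\sharp)\xrightarrow{\ b\ }R\Gamma(Y,\DR\cM_Y).
\]
It is enough to show that the homotopy fibres of $a$ and $b$ have no cohomology
in degree less than $n$.

We start with $b$. Put $\cL=\cM^\nabla$. Let $\mathcal{K}$ be the cone of
$\DR\cM^\sharp\to R\kappa_*\cL$ on $X_R$. Let $\mathcal{K}_Y$ be the cone of
$\DR\cM_Y\to Rj_*(\cL_{|Y^\circ})$ on $Y$. They are supported on $\Delta$ and on
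$Y\cap D$ respectively. On an open set $W$ as in \ref{transportsec},
proposition~\ref{sheaf} gives $\cM^\sharp=\rho^*\cM_Y$. By the relative
Poincar\'e lemma, $\DR\cM^\sharp=\rho^{-1}\DR\cM_Y$ on $W$. Similarly
$R\kappa_*\cL=\rho^{-1}Rj_*(\cL_{|Y^\circ})$ on $W$. So $\mathcal{K}$ is
constant along the fibres of the line bundle $\Delta\to Y\cap D$, and its
restriction to the zero section is $\mathcal{K}_Y$. Thus
$R\Gamma(X_R,\mathcal{K})\to R\Gamma(Y,\mathcal{K}_Y)$ is an isomorphism. It
follows that the fibre of $b$ is the relative cohomology
$R\Gamma(U,Y^\circ;\cL)$. It vanishes in degree less than $n$ by \eqref{top}.

We now treat $a$. Let $q^\sharp:X^\sharp\to\overline X$ be the map induced by
the contraction of \ref{contraction}. The fibre of $a$ is the local cohomology
of $Rq^\sharp_*\DR\cM^\sharp$ at the finite set $P$. Fix a point $0\in P$. Embed
a small neighbourhood of it as a closed subspace of a ball
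$\mathbb{B}\subset\C^N$. Let $h$ be the resulting proper map from an open subset
of $X^\sharp$ to $\mathbb{B}$.

The module $\cM^\sharp$ is algebraic, so it has a global good filtration. Hence
its direct image $h_+\cM^\sharp$ has holonomic cohomology. Moreover $h_+$
commutes with the De Rham functor and with algebraic local cohomology
\cite{Kas03,Meb04}. Since $\cM^\sharp$ is localized along the divisor
$h^{-1}(0)$, we get
\begin{equation}\label{nolocal}
R\Gamma_{[0]}\,h_+\cM^\sharp=0 .
\end{equation}
Away from $0$, the map $h$ is a closed immersion, so $h_+\cM^\sharp$ is
concentrated in degree $0$ there. If $h_+\cM^\sharp$ had cohomology in negative
degree, its lowest cohomology module would be supported at $0$. That module
would survive in $R\Gamma_{[0]}\,h_+\cM^\sharp$, contradicting \eqref{nolocal}.
So $h_+\cM^\sharp$ lies in non negative degrees.

By Kashiwara's perversity theorem \cite{Kas75}, the complex
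\[
Rh_*\DR\cM^\sharp[n]\simeq\DR(h_+\cM^\sharp)[N]
\]
therefore lies in non negative perverse degrees. Its local cohomology at $0$
then vanishes in negative degree. Hence the fibre of $a$ has no cohomology in
degree less than $n$, and Theorem~\ref{cohomology} is proved. \qed

\end{document}
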